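# Ergodicity of standard maps with random $C^2$ potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Gaussian random function $W$ of class $C^2$ on the circle with the following property. For every $C^3$ potential $V_0$ and every $\varepsilon>0$, the standard map with potential $V_0+\varepsilon W$ is almost surely weakly mixing and has a positive Lyapunov exponent almost everywhere. The perturbation is sampled once and then kept fixed. It follows that the standard map of a generic $C^2$ potential is ergodic, and that the momentum of almost every orbit is recurrent and unbounded. The main tools are an estimate on repeated close returns and a resampling argument that joins local ergodic components.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. The *standard map*, or kicked rotor, with potential $V\in C^2(\mathbb T)$ is
$$g_V(q,p)=\big(q+p+V'(q),\ p+V'(q)\big).$$
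It preserves area on the cylinder $\mathbb T\times\mathbb R$ and on the tori $\mathbb T_L=\mathbb T\times\mathbb R/L\mathbb Z$, $L\in\mathbb N$. Since the work of Chirikov [Chi], who took $V$ to be a cosine, these maps have been the test case for two questions about conservative systems. Are they ergodic? Do they have positive Lyapunov exponents? See [Si].

We answer both questions affirmatively for typical $C^2$ potentials. By Theorems A and B, an arbitrarily small random perturbation of any $C^3$ potential almost surely gives a weakly mixing map with non-zero exponents. This applies to Chirikov's map at every coupling, and to the integrable case $V=0$. By Corollary C, weak mixing is also generic in the sense of Baire.

Some restriction on the regularity is necessary. If $V$ is small in $C^5$, invariant circles prevent ergodicity [He]. Large coupling does not remove all obstructions, since elliptic islands are abundant there [Du]. Ergodicity is known for hyperbolic sawtooth maps, which are discontinuous [Ch]. Blumenthal, Xue and Young [BXY] obtained positive exponents at large coupling in the presence of noise that is renewed at each step. Berger and Turaev [BT] created positive entropy by smooth perturbations that leave the class of standard maps. We know of no result in the literature giving ergodicity for a $C^2$-dense set of potentials.

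The closest work is that of Tang and Li [TL], who recently proved that ergodicity is generic among all $C^1$ volume-preserving diffeomorphisms. We share three devices with their proof: independent perturbations at many scales, conditional independence of derivatives along an orbit, and the comparison of the finest scale with a Markov chain.

Their perturbations are supported in small balls of phase space, whereas a perturbation of $V$ acts on an entire vertical strip. At scale $r$ there are then only $r^{-1}$ independent parameters. An orbit uses them up long before the time $r^{-2}$ that it needs to diffuse across the torus. Moreover, every standard map is reversible, so that a single coincidence makes an orbit retrace all its positions.

We therefore do not follow the diffusion. We first show that the points whose orbits keep returning within distance $r$ of earlier positions have area about $r^{4/3}$ or less (Proposition 4.4). Estimating returns by varying individual kicks goes back to Kaloshin and Hunt [KH]. What matters here is an exponent well above one. Outside this small set, a finite-time version of Hopf's argument [Ho] divides the phase space into classes. There are so few classes that they survive the resampling of $V$ on a short arc. On the other hand, resampling slides the future of an orbit against its past, so it would destroy any interface between two classes. Hence there is essentially one class.

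## 2. Main results

### 2.1. The random potential

Fix a smooth function $\chi:\mathbb R\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. A *cell of generation* $j\ge3$ is a half-open dyadic arc $c\subset\mathbb T$ of length $h=2^{-j}$. Let $q_c$ be its midpoint, $c^*$ the open arc of radius $2h$ about $q_c$, and $u_c=(q-q_c)/h$. Set
$$W(q)=\sum_{j\ge3}\ \sum_{|c|=2^{-j}}a_j\,4^{-j}\,\chi(u_c)\big(\xi_cu_c+\tfrac12\zeta_cu_c^2\big),$$
where the $\xi_c,\zeta_c$ are independent standard Gaussian variables.

To define the amplitudes, let $\mathcal X=\{X_1,X_2,\dots\}$, where $X_1=100$ and $X_{k+1}=100\cdot2^{X_k}$. Put
$$a_{3X/5}=X^{-2},\quad a_X=X^{-120}\quad(X\in\mathcal X),\qquad a_j=j^{-4000}\ \text{ otherwise}.$$
The exponents are not optimized. Almost surely $|\xi_c|,|\zeta_c|\le j$ for all but finitely many cells. Since $\sum ja_j<\infty$, the series converges in $C^2$.

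### 2.2. Weak mixing and hyperbolicity

Throughout, $V_0\in C^3(\mathbb T)$ and $\varepsilon>0$ are arbitrary, $V=V_0+\varepsilon W$, and $g=g_V$.

**Theorem A.** *Almost surely, $g$ is weakly mixing on $\mathbb T_L$ for every $L$. In particular, it is ergodic.*

**Theorem B.** *Almost surely, $\lim_{n\to\infty}\frac1n\log\|Dg^n(x)\|>0$ for almost every $x$.*

**Corollary C.** *The potentials whose standard map is weakly mixing on every $\mathbb T_L$ form a dense $G_\delta$ subset of $C^2(\mathbb T)$.*

**Corollary D.** *For every such potential, almost every orbit on the cylinder satisfies*
$$\limsup_{n\to\infty}p_n=+\infty,\qquad\liminf_{n\to\infty}p_n=-\infty,\qquad\liminf_{n\to\infty}|p_n-p_0|=0.$$

**Remark 2.1.** We make no assertion about the unperturbed analytic map, or about potentials with Hölder second derivative. Nor do we claim positive metric entropy, since Pesin's formula is not available for general $C^1$ maps.

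### 2.3. Almost invariant functions

Theorem A follows from a finite-scale statement. Let $\mathbb S=\mathbb T\times\mathbb R\times\mathbb Z$ and $\hat g(x,n)=(gx,n+1)$. For $X\in\mathcal X$ write $\rho=2^{-X}$. A map $u$ from $\mathbb S$ to the unit ball of a Hilbert space is *admissible* if it is $2^{X^4}$-Lipschitz and
$$\int_{\mathbb T\times[k,k+1]\times\{n\}}\|u\circ\hat g-u\|\le\rho^{100}\qquad\text{for all }k,n\in\mathbb Z.$$

**Theorem E.** *For every $L$ there are numbers $\eta_X\to0$ such that, with probability at least $1-\eta_X$, every admissible $u$ satisfies*
$$\int_{\mathbb T}\int_0^L\!\!\int_0^L\|u(q,p,0)-u(q,p',0)\|\,dp\,dp'\,dq\le\eta_X.$$

### 2.4. Organization of the paper

Section 3 contains preliminaries, and Section 4 the estimates on close returns. In Section 5 we prove Theorem B and, assuming Theorem E, Theorem A and the corollaries. Section 6 develops the finite-time Hopf argument. Theorem E is proved in Section 7.

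## 3. Random kicks

### 3.1. Conventions

From now on, *the coefficients of generation $j$ are conditioned to lie in $[-j,j]$*. This is no restriction. On the event that these bounds hold beyond some generation, the Gaussian law of $W$ is absolutely continuous with respect to a countable sum of translates of the conditioned law by smooth functions. The translations can be absorbed in $V_0$.

The letter $C$ denotes constants that may depend on $V_0$, $\varepsilon$ and $L$. The symbol $o(1)$ refers to $X\to\infty$, and logarithms are in base $2$.

We now have $\|V\|_{C^2}\le C$. Changing the coefficients of a cell of length $h$ changes $V'$ by at most $Ch$, and only on $c^*$. Where $|u_c|\le1$, the cell contributes
$$\varepsilon a_jh(\xi_c+\zeta_cu_c)\ \text{ to }V',\qquad\varepsilon a_j\zeta_c\ \text{ to }V''.\tag{3.1}$$

Write $g^tx=(q_t,p_t)$, so that
$$q_{t+1}-2q_t+q_{t-1}=V'(q_t).$$
Let $m$ denote area, and let $\mathbb P$ be the product of the law of the coefficients with $m$ on $\mathbb T_1$. The pair $(q_0,q_1)$ is uniformly distributed and independent of $V$. The joint law of $V$ and $(q_t)$ is invariant under shifts and under reversal of time. By (3.1) with $j=3$, the triple $(q_{-1},q_0,q_1)$ has bounded density.

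An interval of times is *$s$-separated* if the corresponding points $q_t$ are pairwise at distance at least $s$.

### 3.2. The derivative along an orbit

Put $v_t=2+V''(q_t)$. In the coordinates $(q_t,q_{t-1})$, the derivative of $g$ is
$$M(v_t)=S(v_t)R,\qquad S(v)=\begin{pmatrix}1&v\\0&1\end{pmatrix},\quad R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Let $A_n=M(v_n)\cdots M(v_1)$. Call a random variable *$b$-spread* if its density is at most $C/b$ everywhere, and at least $1/(Cb)$ on an interval of length $b/C$.

**Lemma 3.1.** *Let $j$ be large, and let $E$ be the event that $[1,n]$ is $20\cdot2^{-j}$-separated. There is a $\sigma$-algebra containing $E$ such that on $E$, outside an event of probability $Cne^{-j^2/20}$, the variables $v_1,\dots,v_n$ are conditionally independent and $a_j$-spread.*

*Proof.* Reveal $(q_0,q_1)$ and all generations other than $j$. At time $t=1,2,\dots$, let $c$ be the cell of generation $j$ containing $q_t$. Reveal $\theta_t=\xi_c+\zeta_cu_c(q_t)$, and the coefficients of the other cells of that generation that contribute at $q_t$. This determines $q_{t+1}$. Stop as soon as separation fails.

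Before stopping, different times use different cells. So the variables $\zeta_c$ of the visited cells are conditionally independent, each conditioned only on its own $\theta_t$. If $|\theta_t|\le j/2$, this law is a Gaussian of variance in $[4/5,1]$, truncated at distance at least $j/4$ from its mean. Now use (3.1). ∎

The next lemma is a variant of arguments of Furstenberg [Fu] and Kunz–Souillard [KS]; compare [TL, Lemma 2.2].

**Lemma 3.2.** *If $v_1,\dots,v_n$ are independent and $b$-spread, with $b\le1$, then $\mathbb E\|A_n\|^{-1}\le Ce^{-b^2n/C}$.*

*Proof.* Let $\pi$ be the unitary representation of $SL(2,\mathbb R)$ on $L^2(\mathbb{RP}^1)$. Then $\langle\pi(A)1,1\rangle\ge\|A\|^{-1}$. With $T_t=\mathbb E\,\pi(S(v_t))$, it suffices to prove $\|T_{t+1}\pi(R)T_t\|\le1-b^2/C$.

For an independent copy $v_t'$ of $v_t$,
$$\|\phi\|^2-\|T_t\phi\|^2=\tfrac12\,\mathbb E\|\pi(S(v_t-v_t'))\phi-\phi\|^2.$$
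The function $s\mapsto\|\pi(S(s))\phi-\phi\|$ is even and subadditive. So the right side is at least
$$C^{-1}b^2\sup_{|s|\le1}\|\pi(S(s))\phi-\phi\|^2.$$

Suppose that $\|T_{t+1}\pi(R)T_t\phi\|=1-o(b^2)$ along a sequence of unit vectors $\phi$. Since $T_t$ commutes with $\pi(S(s))$, both $\psi=T_t\phi$ and $\pi(R)\psi$ are asymptotically invariant under $S(s)$. A weak limit of the densities $|\psi|^2$ is then a probability measure on $\mathbb{RP}^1$ invariant under both the upper and the lower unipotent subgroups. No such measure exists. ∎

## 4. Close returns

Let
$$d_t=\min_{0\le i<t}|q_t-q_i|.$$
In this section all times are at most $n$, where $n\ge2$, and $\Lambda$ stands for quantities bounded by $n^C$.

### 4.1. Varying one or two kicks

**Lemma 4.1.** *Let $k\ge1$ and $2^{-n}\le h,h'\le h_0\le1$. Let $E$ be a condition on $q_{-1},\dots,q_{k+4}$. Let $E^+$ be its enlargement obtained by moving $q_{k+1},\dots,q_{k+4}$ by at most $h_0/1000$.*

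(i) *We have $\mathbb P(E,\ d_k\ge h,\ d_{k+1}\le s)\le\Lambda\frac sh\,\mathbb P(E^+)$.*

(ii) *Let $t\ge k+3$. Let $F$ be the event that $q_k$ and $q_{k+1}$ are at distance at least $h$ and $h'$, respectively, from all other $q_i$ with $0\le i<t$, while $q_{t-1}$ and $q_t$ are within $s$ and $s'$ of $\{q_0,\dots,q_k\}$. Then*
$$\mathbb P(E\cap F)\le\Lambda\frac{ss'}{hh'}\,\mathbb P(E^+).$$

*Proof.* Use cells $c$ and $c'$ whose lengths are comparable to small fixed multiples of $h$ and $h'$.

(i) Fix $(q_0,q_1)$ and all coefficients except $\xi_c$. Suppose that $q_k\in c$ and $d_k\ge h$ for one value of $\xi_c$. Then $c^*$ misses $q_0,\dots,q_{k-1}$, so $q_{-1},\dots,q_k$ do not depend on $\xi_c$. If $E$ holds for one value of $\xi_c$, then $E^+$ holds for all values. By (3.1), $q_{k+1}$ has density at most $\Lambda/h$. Integrate, and sum over $c$.

(ii) Suppose that $q_k\in c$ and $q_{k+1}\in c'$, and vary $\xi_c,\xi_{c'}$. On $F$, the pair $(q_{k+1},q_{k+2})$ has density at most $\Lambda/(hh')$. It must lie in the subset of $c'\times\mathbb T$ of pairs whose continuation avoids $c^*\cup c'^*$ at times $k+2,\dots,t-1$ and ends in the prescribed target. This subset does not depend on $\xi_c,\xi_{c'}$. Since $g$ preserves area, the sum over $c'$ of the areas of these subsets is at most $Cn^2ss'$. Conclude as in (i). ∎

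### 4.2. The cost of a closer return

**Lemma 4.2.** *Let $k,f,\Delta,P$ be positive integers with $f+4\Delta\le n$. Let $E$ be as above, and let $E^+$ now allow moves of size $2^{-f}/100$. Let $F_1$ be the event that $d_k\ge2^{-f}$ and that, for some $t>k$,*

- *$d_t\le2^{-f-\Delta}$;*
- *$[k,t]$ splits into at most $P$ intervals, each $2^{-f}$-separated.*

*Let $F_2$ be the event that, in addition,*

- *$d_{k+1}\ge2^{-f}$, and $d_j\le2^{-f-\Delta}$ for some $j\in(k,t)$;*
- *any three consecutive times in $[k,t]$ are $2^{-f}$-separated.*

*Then*
$$\mathbb P(E\cap F_1)\le\Lambda^P2^{-\Delta}\,\mathbb P(E^+),\qquad\mathbb P(E\cap F_2)\le\Lambda^P2^{-4\Delta/3}\,\mathbb P(E^+).$$

*Proof.* Take $t$ and $j$ as small as possible. For $F_2$ we may assume $d_j>2^{-f-2\Delta}$, since otherwise the argument for $F_1$ applies with $2\Delta$. Define levels
$$y_i=\max\{f,\lceil\log(1/d_i)\rceil\}\quad(k\le i<t),\qquad y_t=f+\Delta.$$

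Call *division points* the time $j$ and the times within distance $1$ of an endpoint of one of the $P$ intervals. Fix these points, and the levels at all times within distance $3$ of them. There are at most $\Lambda^P$ choices.

We now remove the constraints on the orbit from right to left, using Lemma 4.1 with $h_0=2^{-f}$. We say that a step *costs* $\gamma$ if it produces a factor $\Lambda2^{-\gamma}$. At most four applications of the lemma enlarge $E$.

By Lemma 4.1(i), a unit step $[a,a+1]$ costs $y_{a+1}-y_a$. (If $y_{a+1}=f$, there is nothing to prove.)

Next, let $b\ge a+3$, and suppose that all pairs of times in $[a,b]$, except possibly $(a,b)$, are $2^{-f}$-separated. We claim that $[a,b]$ costs
$$y_b-y_a+(y_{b-1}-y_{a+1})^+.\tag{4.1}$$
There are three cases.

- If $y_{b-1}\le y_{a+1}$, use the last and the first unit steps, and forget the constraints between them.
- If $y_{b-1}>y_{a+1}$ and $y_b>f$, then the earlier points nearest to $q_{b-1}$ and $q_b$ have indices at most $a$. Lemma 4.1(ii) gives the cost $y_{b-1}+y_b-y_a-y_{a+1}$.
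- If $y_{b-1}>y_{a+1}$ and $y_b=f$, forget the time $b$. By the preceding cases, or by unit steps, $[a,b-1]$ costs $y_{b-1}-y_a$. This is at least (4.1).

In particular, each separated interval $[a,b]$ costs $y_b-y_a$. The costs add up to $y_t-y_k=\Delta$, which proves the first bound.

On $F_2$, let $a<b$ be consecutive division points in $[k+1,j]$. Either $b=a+1$, or $[a-1,b+1]$ is separated. In both cases (4.1) applies to $[a-1,b+1]$ and gives the extra cost $(y_b-y_a)^+$. These extra costs add up to at least $y_j-y_{k+1}\ge\Delta$. If we select every third interval $[a,b]$, the enlarged intervals do not overlap. One of the three selections gains at least $\Delta/3$. ∎

**Lemma 4.3.** *For large $n$, the interval $[0,n]$ is $2^{-C\log^2n}$-separated with probability at least $1-n^{-2}$.*

*Proof.* Let $\Delta=\lceil C_1\log n\rceil$ with $C_1$ large. Let $E_l$ be the event that any $2^l$ consecutive times in $[0,n]$ are $2^{-l\Delta}$-separated. Then $E_1$ fails with probability at most $n^{-4}$. Lemma 4.2 with $P=2$, and stationarity, give $\mathbb P(E_l\setminus E_{l+1})\le n\Lambda^22^{-\Delta}\le n^{-4}$. Sum over $l\le1+\log n$. ∎

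### 4.3. Repeated returns

An *$\ell$-loop* is an interval $[i,j]$ with $i<j$ and $|q_i-q_j|\le2^{-\ell}$. Loops are *consecutive* if their interiors are disjoint. By the greedy algorithm, an interval that cannot be split into $P$ intervals, each $2^{-\ell}$-separated, contains $P$ consecutive $\ell$-loops.

**Proposition 4.4.** *For every $s\in\mathbb N$ and $\eta>0$ there is $B$ with the following property. For large $X$, $n\le X^{s/2}$ and $0\le\ell\le2X$, the probability that $[0,n]$ contains*

(a) *$B$ consecutive $\ell$-loops is at most $2^{-4\ell/3+\eta X}$;*

(b) *an $\ell$-loop is at most $2^{-\ell+\eta X}$;*

(c) *two consecutive $\ell$-loops is at most $2^{-31\ell/30+\eta X}$.*

*Proof.* We may assume that $\ell$ is an integer. Put $P=\lfloor X^{2/3}\rfloor$, $\Delta=\lceil\eta X/10\rceil$, $f_i=i\Delta$ and $I=\lceil20/\eta\rceil$. We apply Lemma 4.2 with $\Lambda$ a power of $X$, so that $\Lambda^P=2^{o(X)}$. Factors $2^{o(X)}$ are omitted below. In particular, we may fix any bounded number of times and integer levels.

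**(a)** We use induction on $s$, the case $s=0$ being trivial. Let $B'$ correspond to $s-1$ and $\eta/2$, and take $B=4I+10$.

*The starting point.* Among pairs of times that differ by $1$ or $2$, choose one whose positions are closest. Shift and, if necessary, reverse time, so that this pair is $(-1,0)$ or $(-1,1)$ and at least $2I+4$ of the loops lie in nonnegative times.

Let $z$ be the integer part of minus the logarithm of the distance for this pair. Define $z_1$ in the same way from $d_1$, and truncate both at $\ell$. Then $z_1\le z$. Given values of $z$ and $z_1$ have probability at most
$$C2^{-z-z_1}.\tag{4.2}$$

*The stages.* For each $i$ with $z_1<f_i$ and $f_{i+1}\le\ell$, we define a stage $[k_i,t_i]$. The first stage starts at time $1$. Given $k_i$, let $t_i$ be the second time $t>k_i$ with $d_t\le2^{-f_{i+1}}$. Let $k_{i+1}$ be the last $k\in[k_i,t_i)$ with $d_k,d_{k+1}>2^{-f_{i+1}}$. If there is none, let $k_{i+1}=k_i$.

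Each stage contains the right endpoints of at most two of our loops, so all stages exist. By construction,
$$d_{k_i}>2^{-f_i},\qquad t_i\le k_{i+1}+4.$$
If $f_i>z$, then any three consecutive times are $2^{-f_i}$-separated, and $d_{k_i+1}>2^{-f_i}$.

Call stage $i$ *tame* if it splits into at most $P$ intervals, each $2^{-f_i}$-separated. Let $i_*$ be the last stage that is not tame, and put $y=f_{i_*}$. If all stages are tame, put $y=z_1$.

Apply Lemma 4.2 to the stages after $i_*$, starting from the last. At stage $i$, the event $E$ records the starting conditions and the earlier stages. The starting conditions involve only $q_{-1},q_0,q_1$, which are never moved. All other conditions compare distances with thresholds at least $2^{-f_i-1}$. So all the enlargements together change these thresholds by a factor at most $2$.

Each of these stages costs $\Delta$, and those with $f_i>z$ cost $4\Delta/3$. The total is at least
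$$\ell-y+\tfrac13\big(\ell-\max\{y,z\}\big)-3\Delta.\tag{4.3}$$

*The remaining event.* We claim that it costs at least
$$\tfrac43y+(z-y)^+-\Delta-\eta X/2.\tag{4.4}$$
If all stages are tame, this follows from (4.2).

Otherwise, stage $i_*$ contains $P$ consecutive $y$-loops. Hence $B'$ of them lie after time $10I$, in an interval of length at most $X^{(s-1)/2}$. By induction, this costs $4y/3-\eta X/2$.

Put $f=y+\Delta$. At most $2I$ times $t\le t_{i_*}$ have $d_t\le2^{-f}$. Each such $q_t$ is within $2^{-f-1}$ of at most one of the remaining points. So for some $k\le4I$, the point $q_k$ is at distance at least $2^{-f-1}$ from $q_{k+1},\dots,q_{t_{i_*}}$. We include this condition, and the $B'$ loops, in the record of stage $i_*$.

If $z>f+2$, read the orbit backwards from $t_{i_*}$. Apply the first bound of Lemma 4.2 between the times $k$ and $-1$, with one-point intervals. This costs $z-f-O(1)$ and does not affect the $B'$ loops. This proves (4.4).

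The sum of (4.3) and (4.4) is at least $4\ell/3-4\Delta-\eta X/2$, and (a) follows.

**(b)** Define $z_1$ as above, without shifting time; its value costs $z_1$. Now let $t_i$ be the first time with $d_t\le2^{-f_{i+1}}$, and put $k_{i+1}=t_i-1$. Each tame stage costs $\Delta$. By (a), the last stage that is not tame costs at least $f_{i_*}-\eta X/2$.

**(c)** Let $y=\lfloor4\ell/5\rfloor$ and $y'=\lfloor9\ell/10\rfloor$. We use (a) and (b) with a smaller $\eta$. By (a), outside an event of cost $16\ell/15$, the interval $[0,n]$ splits into at most $P$ intervals, each $2^{-y}$-separated.

Suppose that there is a $y'$-loop of length $1$ or $2$. One of the two $\ell$-loops lies on one side of its midpoint. Start there, as in (a). By (4.2) and the first bound of Lemma 4.2 with $f=\max\{y,z_1+1\}$, the cost is at least $y'+\ell-y$. Up to a constant, this is $11\ell/10$.

Otherwise, let $j\ge3$ be the first time with $d_j\le2^{-y'}$. Apply the second bound of Lemma 4.2 with $k=j-2$, $f=y'$ and $E=\{d_j\le2^{-y'}\}$, and then apply (b). The cost is $y'+\frac43(\ell-y')\ge31\ell/30$. ∎

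## 5. Weak mixing and Lyapunov exponents

In this section we assume Theorem E.

**Theorem A.** *Almost surely, $g$ is weakly mixing on $\mathbb T_L$ for every $L$.*

*Proof.* Normalize the area of $\mathbb T_L$. Let $\phi$ be real and continuous, with mean zero and $|\phi|\le1$. Put $\Phi=\phi\otimes\phi$, $G=g\times g$ and $T=\rho^{-300}$. The projection of $\Phi$ onto the $G$-invariant functions has norm at most that of any Birkhoff average. So it suffices to show that the expectation of
$$\Big\|\frac1T\sum_{k<T}\Phi\circ G^k\Big\|_2^2=\sum_{k=2}^Tw_k\langle\Phi,\Phi\circ G^k\rangle+O(1/T),\qquad w_k=\frac{2(T-k)}{T^2},\tag{5.1}$$
tends to zero.

Let $\sigma=2^{-X^3}$, and fix all generations except generation $X^3$. Let $\mathsf P$ be the Markov operator obtained by resampling that generation at every step. Put $\mathsf Q=\mathsf P\otimes\mathsf P$ and
$$u=\sum_{k=2}^Tw_k\mathsf Q^k\Phi.$$

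The chain $\mathsf Q$ and the orbit of $G$ have the same law until two of the positions visited come within $10\sigma$ of each other. By Lemma 4.3, this happens before time $T$ with probability at most $2T^{-2}+CT^2\sigma$. Hence the expectation of (5.1) equals $\mathbb E\langle\Phi,u\rangle+o(1)$.

By (3.1), the law of $q_1$ under $\mathsf P$ depends on the initial point in a $2^{CX^3}$-Lipschitz way in total variation. The same is true of the conditional law of $q_2$ given $q_1$. Thus $u$ is $2^{X^4}$-Lipschitz.

Moreover, $\|\mathsf Qu-u\|_\infty\le C/T$, and so
$$\mathbb E\|u\circ G-u\|_2^2\le2\,\mathbb E\langle u,u-\mathsf Qu\rangle+C\sigma\le C/T.$$
Therefore, with probability $1-o(1)$, the map
$$(x,n)\longmapsto u(x,g^n\,\cdot\,)\in L^2(\mathbb T_L)$$
is admissible.

By Theorem E, $u((q,p),x')$ is $o(1)$-close in $L^1$ to a function $v(q,x')$. Almost invariance then shows that $v(q_1,gx')$ is close to $v(q_0,x')$. Since $q_0$ and $q_1$ are independent, $u$ is close to a function of $x'$ alone. As $u$ is symmetric, it is close to a constant. Hence $\mathbb E\langle\Phi,u\rangle\to0$. ∎

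**Theorem B.** *Almost surely, the upper Lyapunov exponent of $g$ is positive almost everywhere.*

*Proof.* We use a doubling argument in the spirit of [GS]. Let $\gamma_n(V)=\int\log\|A_n\|\,dm$. By ergodicity, the exponent equals $\lim\gamma_n/n$ almost everywhere. Write
$$A_{2n+3}=A'\,M(v_{n+3})M(v_{n+2})M(v_{n+1})\,A_n.$$

Apply Lemma 4.3, and Lemma 3.1 with $j=\lceil C\log^2n\rceil$. Outside an event of probability $Cn^{-2}$, the three middle variables are conditionally independent of each other and of $A',A_n$, with densities at most $n^C$.

The middle product is affine in each variable, and its coefficients span all $2\times2$ matrices. So some entry of $A_{2n+3}$ has a coefficient of size at least $\|A'\|\|A_n\|/C$. For a bounded variable $v$ with density at most $n^C$,
$$\mathbb E\log|s+s'v|\ge\log\max\{|s|,|s'|\}-C\log n.$$
Using this three times, we find that the nonnegative quantity $D_n=2\gamma_n-\gamma_{2n+3}+C$ satisfies $\mathbb ED_n\le C\log n$.

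Let $n_0=X^{10}$ and $n_{k+1}=2n_k+3$. Then
$$(n_0+3)\lim_{n\to\infty}\frac{\gamma_n}n\ \ge\ \gamma_{n_0}-\sum_{k\ge0}2^{-k}D_{n_k},$$
and the sum has expectation at most $C\log X$. By Lemma 4.3, Lemma 3.1 with $j=3X/5$, and Lemma 3.2, we have $\gamma_{n_0}\ge X^5$ with probability $1-o(1)$. Let $X\to\infty$. ∎

*Proof of Corollary C.* For fixed $\phi$ and $L$, the infimum over $T$ of the left side of (5.1) is upper semicontinuous in $V$. Weak mixing on $\mathbb T_L$ means that it vanishes for a countable dense set of $\phi$, and so is a $G_\delta$ condition. Density follows from Theorem A, since $V_0$ and $\varepsilon$ are arbitrary. ∎

*Proof of Corollary D.* We have $p_n-p_0=\sum_{t<n}V'(q_t)$ and $\int V'=0$. Atkinson's theorem [At] states that the Birkhoff sums of an integrable function of mean zero over an ergodic system almost surely accumulate at $0$. This gives the last equality.

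Suppose that $F=\sup_{n\ge0}(p_n-p_0)$ is finite on a subset of $\mathbb T_1$ of positive measure. Then it is finite almost everywhere, and $\psi=F-F\circ g-V'\ge0$. The Birkhoff averages of $\psi$ tend to $0$ in measure, so $\psi=0$. Thus $e^{\pi i(p+F)}$ is a non-constant invariant function on $\mathbb T_2$, a contradiction. The infimum is treated in the same way. ∎

## 6. A finite-time Hopf argument

### 6.1. Regular points

Fix a large $X\in\mathcal X$ and put $N=X^{250}$. The two distinguished generations have the following parameters.

| | scale $r_i$ | amplitude $b_i$ | time $\tau_i=X^6b_i^{-2}$ | bound $K_i=X\tau_i^2/b_i$ |
|---|---|---|---|---|
| coarse, $i=1$ | $\rho^{3/5}$ | $X^{-2}$ | $X^{10}$ | $X^{23}$ |
| fine, $i=2$ | $\rho$ | $X^{-120}$ | $X^{246}$ | $X^{613}$ |

We often drop the index $i$. Summing separately over the scales at least $r$ and the scales below $r$ gives
$$|V''(q)-V''(q')|\le C|q-q'|/r+K^{-5}.\tag{6.1}$$

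For $1\le t<\tau$, let $J_t^\pm$ be the tridiagonal matrix with diagonal $v_{\pm t},\dots,v_{\pm(\tau-1)}$ and off-diagonal entries $-1$. Set $\det J_\tau^\pm=1$. Regard $q_{\pm\tau}$ as functions of $x=(q_0,p_0)$. The linearized equation gives
$$|\partial q_{\pm\tau}/\partial p_0|=|\det J_1^\pm|.$$
Along a level curve of $q_{\pm\tau}$,
$$dq_{\pm t}/dq_0=\det J_{t+1}^\pm/\det J_1^\pm\qquad(0\le t<\tau).\tag{6.2}$$
The slopes $dp_0/dq_0$ of these level curves are
$$s^+=1-v_0+(J_1^+)^{-1}_{11},\qquad s^-=1-(J_1^-)^{-1}_{11}.$$

Call $x$ *regular* if, for both signs and all $t$,
$$\|(J_t^\pm)^{-1}\|\le K,\qquad|\det J_1^\pm|\ge2^{X^5},\qquad|s^+-s^-|\ge1/K.$$
Call $x$ *$\pm$-regular* if the first two conditions hold for that sign, with bounds $2K$ and $2^{X^5-1}$.

Let $Z_i\subset\mathbb T_1$ be the set of $x$ such that one of $[1,N]$ and $[-N,-1]$ contains no interval $[t-\tau_i,t+\tau_i]$ with $g^tx$ regular at scale $r_i$.

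**Lemma 6.1.** *For every $\eta>0$ and large $X$, we have $\mathbb E\,m(Z_i)\le r_i^{4/3}\rho^{-\eta}$.*

*Proof.* Divide $[1,N]$ into $X$ equal blocks. By Proposition 4.4(a), one of them is $20r$-separated, outside an event of the allowed probability. Apply Lemma 3.1 to each block. A separated block contains $X^2$ disjoint windows of $2\tau+1$ times, and these are conditionally independent. It suffices to show that the center of each is regular with conditional probability at least $1/2$.

Wegner's estimate [We] states the following. If a symmetric $n\times n$ matrix $J$ has fixed off-diagonal entries and independent diagonal entries with densities at most $D$, then $\|J^{-1}\|>K$ with probability at most $CnD/K$. So the first condition fails with probability at most $C\tau^2/(bK)=C/X$. Varying $v_0$ gives the same bound for the third condition.

By Lemma 3.2, $\|A_{\tau-1}\|\ge2^{2X^5}$ with probability $1-o(1)$. Up to sign, the entries of $A_{\tau-1}$ are $\det J_1^+$ and the minors obtained by deleting the first index, the last index, or both. Their ratios to $\det J_1^+$ are minors of $(J_1^+)^{-1}$ of size at most $2$. Hence $\|A_{\tau-1}\|\le CK^2|\det J_1^+|$, which gives the second condition. Negative times are symmetric. ∎

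### 6.2. Local product structure

Partition $\mathbb T_1$ into squares of side comparable to $rK^{-9}$, and $\mathbb R$ into intervals of length $1/(10K)$. A *label* $\alpha=(i,Q,I^+,I^-)$ consists of a scale, a square, and two such intervals in $[-CK,CK]$. There are at most $X^Cr_i^{-2}$ labels of scale $r_i$.

The *core* $C_\alpha$ is the set of regular points of $Q$ with $s^\pm\in I^\pm$. Let $S_\alpha^\pm$ be the set of $\pm$-regular points of the concentric square $3Q$ with $s^\pm\in3I^\pm$, and let $S_\alpha=S_\alpha^+\cup S_\alpha^-$. Cores of the same scale are disjoint, and each point lies in at most $X^C$ of the sets $S_\alpha$.

We also need versions of these sets that ignore one cell $c$, of length $h\le\rho^{1.1}$. Let $\hat c$ be the $Nh$-neighborhood of $c$, and define
$$C_\alpha^c=\{x\in C_\alpha:\ q_t\notin\hat c\text{ for }|t|\le\tau\},$$
$$S_\alpha^c=\bigcup_\pm\{x\in S_\alpha^\pm:\ q_{\pm t}\notin c^*\text{ for }0\le t\le\tau\}.$$
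These sets do not depend on $(\xi_c,\zeta_c)$. We allow $c=\varnothing$, in which case nothing is removed.

A label together with a lift of its square to $\mathbb S$ is again called a label. Unless a region of $\mathbb S$ is specified, we count labels and measure sets modulo the deck group $\mathbb Z^2$.

**Lemma 6.2.** (i) *We have $m(S_\alpha^c)^2\ge X^{-C}r^2\,m(C_\alpha^c)$.*

(ii) *If $u$ is admissible and $m(C_\alpha)\ge\rho^{10}$, there is a vector $u_\alpha$ with $\int_{S_\alpha}\|u-u_\alpha\|\le\rho^{77}$.*

*Proof.* Let $x$ be $\pm$-regular, and follow the level curve of $q_{\pm\tau}$ through $x$ while $|\Delta q_0|\le rK^{-6}$. As long as $\|(J_1^\pm)^{-1}\|\le3K$, all the $q_{\pm t}$ move by at most $3rK^{-5}$. By (6.1), the $v_{\pm t}$ then change by $O(K^{-5})$.

Consequently, the norms $\|(J_t^\pm)^{-1}\|$ and the determinants $\det J_t^\pm$ change by factors $1+O(\tau K^{-4})$, and the slope changes by $O(K^{-3})$. So the level curve continues as a graph over this whole range.

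Assume that $C_\alpha\ne\varnothing$. Consider these graphs through the points of $S_\alpha^\pm$, over the interval of length $rK^{-6}$ centered at $Q$. Graphs of the same sign are equal or disjoint. Let $\nu^\pm$ be the measure on each family given by length on the central vertical line. Since $\partial_pq_{\pm\tau}$ is nearly constant along each graph, area on their union is comparable to $dq\times\nu^\pm$.

The slopes of graphs of opposite signs differ by at least $1/(2K)$ and at most $CK$. So any two such graphs cross exactly once. The Jacobian of $(q_\tau,q_{-\tau})$ is
$$|\partial_pq_\tau|\,|\partial_pq_{-\tau}|\,|s^+-s^-|.$$
Thus, on the set of crossings,
$$(CK)^{-1}m\le\nu^+\times\nu^-\le CK\,m.\tag{6.3}$$

(i) By (6.3), one of the two families of graphs through $C_\alpha^c$ has measure at least $(m(C_\alpha^c)/CK)^{1/2}$. Each of these graphs contains an arc in $S_\alpha^\pm$, of horizontal length $rK^{-10}/C$, through a point of $C_\alpha^c$.

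By (6.2), $q_{\pm t}$ has nearly constant derivative along this arc. If its range meets $c^*$, that range has length at least $Nh/2$. So $q_{\pm t}\in c^*$ on a proportion at most $C/N$ of the arc. Since $\tau=o(N)$, at least half of the arc lies in $S_\alpha^c$. This proves (i).

(ii) Put $u^+=u\circ\hat g^{\tau}$ and $u^-=u\circ\hat g^{1-\tau}$. By (6.2) and the Lipschitz bound, $u^\pm$ is constant along each graph of that sign, up to $C2^{X^4-X^5}$. On a unit square, $\int\|u^\pm-u\|\le C\tau^2\rho^{100}$. By (6.3),
$$\iint\|u^+-u^-\|\,d\nu^+d\nu^-\le\rho^{99}.$$
Both families have measure at least $\rho^{10}$. Choose for $u_\alpha$ the value of $u^-$ on a suitable graph, and apply Fubini's theorem. ∎

## 7. Joining the local components

Put $\delta=\rho^{1.28}$ and $\delta'=\rho^{1.29}$. Let $H$ be the set of points for which two of $q_{-N},\dots,q_N$ are within $3N\delta$. By Lemma 6.1, Proposition 4.4(b) and Markov's inequality, with probability $1-o(1)$,
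$$m(Z_1)\le\rho^{0.799},\qquad m(Z_2)\le\rho^{1.33},\qquad m(H)\le\rho^{1.279}.\tag{7.1}$$
We assume (7.1) in Sections 7.1 and 7.2. There, $h\in\{\delta,\delta'\}$, and $c$ is a cell of length $h$ or is empty.

### 7.1. A graph of labels

Fix thresholds $\lambda\in[\rho^{10},4\rho^{10}]$ and $\mu\in[\rho^{2.06},4\rho^{2.06}]$. Two labels $\alpha,\beta$ are adjacent in the graph $\Gamma^c$ if $m(C_\alpha^c),m(C_\beta^c)\ge\lambda$ and, for some $|n|\le2N$, the set
$$\{x\in S_\alpha^c:\ \hat g^nx\in S_\beta^c,\ \ q_t\notin c^*\text{ for all }t\text{ between }0\text{ and }n\}\tag{7.2}$$
has measure at least $\lambda$. We call these three sets the *witnesses* of the edge. The graph $\Gamma^c$ does not depend on $(\xi_c,\zeta_c)$, and is a subgraph of $\Gamma=\Gamma^\varnothing$.

We shall use two simple facts.

- The cores and the sets (7.2) of measure less than $4\rho^{10}$, together with their iterates up to time $\pm N$, have total measure at most $\rho^5$.
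- A point of a witness for $\Gamma$ is missing from the corresponding set for $\Gamma^c$ for at most $X^C$ cells $c$.

A *root* is a coarse label, or a fine label with $m(C_\alpha\cap(Z_1\cup H))\ge\mu$. By (7.1), there are at most $3\rho^{-1.261}$ roots. The *$c$-depth* of a label is its distance in $\Gamma^c$ from the set of roots.

Let $H_c\subset H$ be the set of points that visit $\hat c$ twice during $[-N,N]$. Then $\sum_cm(H_c)\le X^Cm(H)$.

**Lemma 7.1.** *Let $\mathcal L$ be a set of fine labels of $c$-depth greater than $j\ge1$, and let $Y=\bigcup_{\alpha\in\mathcal L}S_\alpha^c$. For any $Z\supset Z_2$,*
$$\sum_{\alpha\in\mathcal L}m(C_\alpha^c)\le\rho^{0.029}\Big(\sum_\beta m(C_\beta^c)+m(Y\cap Z)+m(H_c)\Big)+2\rho^5.$$
*Here $\beta$ ranges over the fine labels of $c$-depth greater than $j-1$ whose cores are visited during $[-N,N]$ by points outside $Z$.*

*Proof.* Let $\alpha\in\mathcal L$. A point of $C_\alpha^c\setminus(Z_1\cup H)$ avoids $\hat c$ during $[1,N]$ or during $[-N,-1]$. On that side it visits $C_\beta^c$ for some coarse label $\beta$. Since $\alpha$ is not adjacent to a root, such points have measure at most $\rho^5$. Since $\alpha$ is not a root, it follows that $m(C_\alpha^c)\le5\rho^{2.06}$. Lemma 6.2(i) now gives
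$$m(C_\alpha^c)\le X^C\rho^{0.03}\,m(S_\alpha^c).$$

Discard the labels with $m(C_\alpha^c)<\lambda$. In the same way as above, a point of $S_\alpha^c\setminus(Z\cup H_c)$ reaches some $C_\beta^c$, with $\beta$ fine, without meeting $c^*$. Outside a set of total measure $\rho^5$, the label $\beta$ is adjacent to $\alpha$, and so has $c$-depth greater than $j-1$. Sum over $\alpha$, using that the sets $S_\alpha$ overlap at most $X^C$ times. ∎

First take $c=\varnothing$ and the largest thresholds, $\lambda=4\rho^{10}$ and $\mu=4\rho^{2.06}$. Call a fine label *deep* if its depth for these choices exceeds $50$. Fifty applications of Lemma 7.1, with $Z=Z_2$, show that the deep cores have total measure at most $\rho^{1.35}$.

From now on, $Z$ is the union of $Z_2$ and the set of points that visit a deep core during $[-N,N]$. Thus $m(Z)\le2\rho^{1.33}$.

**Lemma 7.2.** *Let $\lambda\le2\rho^{10}$ and $\mu\le2\rho^{2.06}$. Let $\mathcal L_j^c$ be the set of fine labels that are not deep and have $c$-depth greater than $j$. Then*
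$$\sum_{|c|=h}\ \sum_{\alpha\in\mathcal L_{100}^c}m(C_\alpha^c)\le\rho^{1.305}.$$

*Proof.* Let $\Sigma_j$ be this sum with $j$ in place of $100$. A label that is not deep is joined to a root by at most $50$ edges whose witnesses have measure at least $4\rho^{10}$. This path survives in $\Gamma^c$ unless $c$ removes half of a witness. So each label belongs to $\mathcal L_{50}^c$ for at most $X^C$ cells.

Hence $\Sigma_{50}\le X^C$. For $j>50$, summing Lemma 7.1 over $c$ gives
$$\Sigma_j\le\rho^{0.029}\big(\Sigma_{j-1}+X^Cm(Z)+X^Cm(H)\big)+\rho^3.$$
Iterate fifty times and use (7.1). ∎

### 7.2. Stability of the classes

Consider the roots that lie in the region $|p|,|n|\le N^2$ of $\mathbb S$. There are at most $\rho^{-1.27}$ of them. Partition them into *classes* by the equivalence relation generated by being at distance at most $201$ in $\Gamma$.

Define *$c$-roots* like roots, but counting only points that avoid $c^*$ during $[-N,N]$. Define *$c$-classes* from the $c$-roots and $\Gamma^c$. These do not depend on $(\xi_c,\zeta_c)$.

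From now on, $\lambda/\rho^{10}$ and $\mu/\rho^{2.06}$ are independent and uniformly distributed in $[1,2]$.

**Lemma 7.3.** *For a uniformly random cell $c$ of length $h$, the $c$-roots and $c$-classes coincide with the roots and classes, with probability $1-o(1)$.*

*Proof.* On average, $c$ removes a proportion at most $X^Ch$ of each of the sets involved. The expected number of roots that are not $c$-roots is therefore at most
$$X^Ch\,m(Z_1\cup H)\,\rho^{-2.06}=o(1).$$

Now fix $\mu$. Give each pair of roots, as its weight, the largest $\lambda$ for which they are at distance at most $201$. Take a spanning forest of maximal weight. For every $\lambda$, its edges of weight at least $\lambda$ generate the classes. Realize each edge by an optimal path. This involves at most $C\rho^{-1.27}$ witnesses, chosen independently of $\lambda$.

Suppose that $c$ reduces the measure of a witness from $s$ to $s'$. The probability that $s'<\lambda\le s$ is at most $4(s-s')/s$. The probability that this happens for some witness is therefore at most $X^Ch\rho^{-1.27}=o(1)$. ∎

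Let $x\in\mathbb T\times[-2,L+2]\times\{0\}$. Suppose that its orbit visits, during $[-N,N]$, a core whose label is within distance $100$ of a root. We then assign to $x$ the class of that root, using a fixed rule if there is a choice.

Every point outside $Z$ has a class. Outside a set of measure $C\rho^5$, all the cores visited have adjacent labels, so that all choices give the same class.

Order the labels, and give them independent uniform signs $\pm1$. Give each class the sign of its first root. Let $U(q,p)$ be the sign of the class of $(q,p,0)$, or $1$ if it has no class.

Choose $q\in\mathbb T$ uniformly. Let $c\ni q$ be the cell of length $h$, and put $w=V'(q)$. A point $(q,p)$ has incoming momentum $p$ and outgoing momentum $p+w$. Define two sets:

- $H_h^-$ is the set of incoming momenta for which $|q_t-q|\le2Nh$ for some $t\in[-N,-1]$;
- $H_h^+$ is the set of outgoing momenta for which this happens for some $t\in[1,N]$.

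Considering the first such time shows that $H_h^\pm$ do not depend on $(\xi_c,\zeta_c)$. We suppress $q$ from the notation.

**Lemma 7.4.** *There are functions $U_h^\pm$, not depending on $(\xi_c,\zeta_c)$, such that the following holds with probability $1-o(1)$. For all $p\in[-2,L+2]$ outside a set of length $\rho^{1.3}$,*
$$U(p)=U_h^-(p)\ \text{ if }p\notin H_h^-,\qquad U(p)=U_h^+(p+w)\ \text{ if }p+w\notin H_h^+.\tag{7.3}$$

*Proof.* Define $U_h^-$ off $H_h^-$ in the same way as $U$, but using only the times $[-N,-1]$, the sets $C_\alpha^c$, the graph $\Gamma^c$ and the $c$-classes. Define $U_h^+$ likewise, using the times $[1,N]$. These orbit segments avoid $\hat c$, so the functions do not depend on $(\xi_c,\zeta_c)$.

Suppose that the conclusion of Lemma 7.3 holds, that $(q,p)\notin Z$, and that $p\notin H_h^-$. Then the backward orbit visits $C_\alpha^c$ for some fine label $\alpha$ that is not deep. Thus $U(p)=U_h^-(p)$, unless $\alpha\in\mathcal L_{100}^c$ or the class is ambiguous. The same applies to the forward orbit.

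By Lemma 7.2, the exceptional points $(q,p)$ have total area at most $\rho^{1.304}$. Apply Markov's inequality in $q$. ∎

### 7.3. Proof of Theorem E

Probabilities now refer jointly to the coefficients, the thresholds, the signs and $q$.

**Proposition 7.5.** *For every $\eta>0$, the probability that $U(q,\cdot)$ takes each of the values $\pm1$ on a subset of $[0,L]$ of length at least $\eta$ tends to zero.*

*Proof.* Let $t_0=\delta'X^{-5000}$, and choose $t$ uniformly in $[0,t_0]$. Note that $\rho^{1.3}=o(t_0)$.

For either value of $h$, we can change $w$ by $\pm t$ by translating $\xi_c$. By (3.1), this changes the law of the coefficients by $o(1)$ in total variation. So a property that holds with probability $1-o(1)$ also holds, with such probability, for the translated coefficients. We use this without further comment. All lengths are measured in a fixed bounded interval.

Put
$$D=\{p\in[-1,L+1]:\ U(p)\ne U(p+t)\}.$$
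Call $p$ *free* if $p,p+t\notin H_{\delta'}^-$ and $p+w,p+w+t\notin H_{\delta'}^+$.

*Step 1. With probability $1-o(1)$, the free part of $D$ has length at most $3\rho^{1.3}$.*

Apply (7.3) with $h=\delta'$, both to $w$ and to $w+t$. For free $p$ outside three exceptional sets,
$$U(p)=U_{\delta'}^-(p)=U_{\delta'}^+(p+w+t)=U(p+t).$$
The middle equality comes from the translated potential.

Suppose now that the event in the proposition has probability at least $\eta'>0$ for arbitrarily large $X$. We shall contradict Step 1.

*Step 2. With probability at least $\eta'/4$, we have $|D|\ge\kappa t_0$, where $\kappa>0$ depends only on $\eta$ and $L$.*

Let $\omega(s)$ be the length of the set of $p\in[0,L-s]$ with $U(p)\ne U(p+s)$. This function is subadditive, and on the event in question $\int_0^L\omega\ge\eta^2$. Hence $\omega(t_*)\ge2\kappa t_0$ for some $t_*\in[t_0/2,t_0]$. For each $t\in[0,t_*]$, one of $\omega(t)$ and $\omega(t_*-t)$ is at least $\kappa t_0$.

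*Step 3. A definite part of $D$ is fixed under resampling.*

From now on, $c\ni q$ has length $\delta$. By Proposition 4.4(c), with probability $1-o(1)$, the momenta whose orbits have two consecutive loops of size at most $4N\delta$ in $[-N,N]$ form a set of length at most $\rho^{1.3}$. In particular,
$$|H_\delta^-\cap(H_\delta^+-w')|\le\rho^{1.3}\qquad\text{for }w'=w,\ w\pm t.$$
So every $p$ outside a set of length $4\rho^{1.3}$ satisfies either $p,p+t\notin H_\delta^-$ or $p+w,p+w+t\notin H_\delta^+$.

Let $w_0$ be the value of $w$ at $\xi_c=0$. Put $I^-=[0,L]$ and $I^+=w_0+[-\frac12,L+\frac12]$, and define
$$D^\pm=\{p\in I^\pm:\ p,p+t\notin H_\delta^\pm,\ \ U_\delta^\pm(p)\ne U_\delta^\pm(p+t)\}.$$
These sets do not depend on $\xi_c$. By Step 2 and (7.3), with probability at least $\eta'/5$ one of them has length at least $\kappa t_0/3$.

We treat the case of $D^-$. For $D^+$, exchange the roles of incoming and outgoing momenta. By (7.3), $D^-$ is contained in $D$ up to a set of length $2\rho^{1.3}$.

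*Step 4. Most of $D^-$ is free.*

Since $H_{\delta'}^-\subset H_\delta^-$, only the conditions on outgoing momenta need to be checked. Let $\tilde H\subset H_{\delta'}^+$ consist of the momenta for which the *first* return to within $2N\delta$ of $q$ is already within $2N\delta'$. This set does not depend on $\xi_c$. By Proposition 4.4(b), $|\tilde H|\le\rho^{1.288}$ with probability $1-o(1)$.

The orbits from $H_{\delta'}^+\setminus\tilde H$ have two consecutive loops of size at most $4N\delta$. So this set has length at most $\rho^{1.3}$, as in Step 3.

Given all the other variables, $w$ has density at most $X^C/\delta$. The expected proportion of $p\in D^-$ for which $p+w$ or $p+w+t$ lies in $\tilde H$ is therefore at most
$$X^C\rho^{1.288}/\delta=o(1).$$

Thus, with probability at least $\eta'/6$, the free part of $D$ has length at least $\kappa t_0/4$. This contradicts Step 1. ∎

*Proof of Theorem E.* Choose $q\in\mathbb T$ and $p,p'\in[0,L]$ uniformly. With probability $1-o(1)$, both $(q,p,0)$ and $(q,p',0)$ have a class. Distinct classes have independent signs. So Proposition 7.5 shows that these two classes coincide with probability $1-o(1)$. Hence, for all potentials outside an event of probability $o(1)$, we can fix thresholds for which they coincide outside a set of triples $(q,p,p')$ of measure $o(1)$.

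Let $u$ be admissible. If $\alpha$ and $\beta$ are adjacent, integrate over the witness (7.2). Lemma 6.2(ii) gives $\|u_\alpha-u_\beta\|\le\rho^{66}$. Two roots of the same class are joined by a path of at most $\rho^{-2}$ edges. So the vectors $u_\alpha$ of all labels within distance $100$ of a given class agree up to $\rho^{60}$.

By Lemma 6.2(ii) and almost invariance, $u$ is therefore $o(1)$-close in $L^1(\mathbb T\times[0,L]\times\{0\})$ to a bounded function that depends only on the class. The error is uniform in $u$, and the theorem follows. ∎
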